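\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\referenza}{}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem \referenza}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Holonomy of compact pluriclosed manifolds]{On the Strominger-Bismut holonomy of compact pluriclosed manifolds}
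\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to trivial summands, the holonomy representations of the Strominger-Bismut connection on compact pluriclosed manifolds. Neither irreducibility nor parallel torsion is assumed. A finite cover of such a manifold is the product of a Ricci-flat K\"ahler manifold and of a manifold whose holonomy algebra lies between the isotropy algebra of a flag manifold and its semisimple part. All these algebras occur. The result comes from a de Rham-Berger theorem for metric connections with closed skew-symmetric torsion, in which compact homogeneous spaces take the place of compact symmetric spaces.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}\tableofcontents

\section*{Introduction}

Yau's Problem 87 \cite{yau} asks what can be said about a compact Hermitian manifold whose holonomy is a proper subgroup of $\mathrm U(n)$. Since Hermitian connections have torsion, the theorems of de Rham and Berger do not apply to them.

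Angella, Otal, Ugarte, and Villacampa \cite{aouv} approached the problem by imposing the K\"ahler symmetries on the curvature of a Gauduchon connection. Their two conjectures are now theorems. On a compact manifold, these symmetries force the metric to be K\"ahler, except for the Chern connection and the {\em Strominger-Bismut connection} $\nabla^+$ \cite{lafuente-stanfield}. For $\nabla^+$, they hold exactly when the torsion is parallel and the metric is {\em pluriclosed}, that is, $\partial\overline\partial\omega=0$ \cite{zhao-zheng}. Such manifolds are classified in \cite{bpt}, after the flat case in \cite{wyz}.

Here we keep the pluriclosed condition, drop every assumption on curvature, and ask which holonomy representations are possible. By {\em holonomy representation} we always mean the action of the holonomy Lie algebra on a tangent space.

The answer for K\"ahler metrics can be phrased as follows. A finite cover of a compact K\"ahler manifold is the product of a Ricci-flat manifold and of a manifold whose holonomy representation is the isotropy representation of a compact Hermitian symmetric space. (The generic holonomy $\mathrm U(n)$ corresponds to $\C\mathbb P^n$.) We show that, for pluriclosed metrics, Hermitian symmetric spaces have to be replaced by flag manifolds.

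\begin{defi}\label{def:flag}
Let $\f g$ be a compact semisimple Lie algebra, possibly zero. Let $\f c_\C\oplus\f n$ be a parabolic subalgebra containing no non-zero ideal of $\f g_\C$, with $\f c\subseteq\f g$ and with nilradical $\f n$. Thus $\f n$ is the isotropy representation of a flag manifold $G/C$. For any subalgebra $\f h$ such that
$$[\f c,\f c]\subseteq\f h\subseteq\f c,$$
we say that the representation $(\f h,\f n)$ is of {\em flag type}.
\end{defi}

\renewcommand{\referenza}{\ref{thm:pluriclosed}}
\begin{thm*}
Every compact pluriclosed manifold has a finite cover which is a Hermitian product $N\times X'$ with the following properties. The factor $N$ is simply-connected, K\"ahler, and Ricci-flat. The holonomy representation of $\nabla^+$ on $T^{1,0}X'$ is $(\f h,\f n\oplus\C^r)$, where $(\f h,\f n)$ is of flag type, $\C^r$ is trivial, and $2r\geq\dim\f c-\dim\f h$.

Conversely, every representation of flag type becomes, after adding a trivial summand, the holonomy representation of $\nabla^+$ on a compact pluriclosed manifold.
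\end{thm*}

The holonomy of $N$ is also of flag type up to a trivial summand. So, up to trivial summands, {\em the Strominger-Bismut holonomy representations of compact pluriclosed manifolds are exactly those of flag type}. They can be read off painted Dynkin diagrams. For instance, if the Euler characteristic is non-zero, then the holonomy of $X'$ is the full isotropy representation of a flag manifold (Corollary \ref{cor:consequences}).

A Hermitian metric is pluriclosed precisely when the torsion $3$-form of $\nabla^+$ is closed \cite{bismut}. Most of the argument uses only this property, and gives the following statement. An {\em isotropy representation of compact type} is a faithful representation of the form $(\f h,\f g/\f h)$, where $\f g$ is the Lie algebra of a compact group and $\f h$ is any subalgebra.

\renewcommand{\referenza}{\ref{thm:closed}}
\begin{thm*}
Let $M$ be a compact Riemannian manifold with a metric connection whose torsion is a closed $3$-form $H$. Then a finite cover of $M$ is a Riemannian product $N\times M'$, with $H$ pulled back from $M'$, such that:
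\begin{itemize}
\item $N$ is a product of simply-connected Ricci-flat manifolds with holonomy $\mathrm{SU}(m)$, $\mathrm{Sp}(m)$, or $\mathrm{Spin}(7)$;
\item the holonomy representation of $M'$ is an isotropy representation of compact type.
\end{itemize}
Conversely, every isotropy representation of compact type occurs on some such $M$, after adding a trivial summand.
\end{thm*}

In both theorems either factor may be a point. Compactness is essential, since locally every subalgebra of $\f u(n)$ is the Strominger-Bismut holonomy algebra of a pluriclosed metric (Remark \ref{rmk:local}). So is the pluriclosed condition: compact quotients of $\mathrm{SL}(2;\C)$ have metrics with Strominger-Bismut holonomy $\mathrm{SO}(3)\subset\mathrm U(3)$ \cite{ouv}, which Theorem \ref{thm:pluriclosed} excludes.

The closest earlier results are of two kinds. Those of the first kind assume that the torsion is parallel, see \cite{bpt, moroianu-schwahn, ni}. Those of the second kind fix the group: if a compact non-K\"ahler pluriclosed manifold has restricted holonomy in $\mathrm{SU}(n)$, then it has a parallel vector field, so that the holonomy reduces to $\mathrm{SU}(n-1)$ \cite{gjs, abls, bfgv}. The inequality $2r\geq\dim\f c-\dim\f h$ extends this reduction to arbitrary holonomy. For reducible holonomy and closed torsion, Stecker \cite{stecker} proved a local submersion theorem. The prospect of obtaining Berger-type theorems with torsion from generalized geometry is raised in \cite{cpr}.

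The proof starts from Leistner's theorem on Lorentzian holonomy \cite{leistner}, which singles out an ideal $\f b\subseteq\f h$ that is a Riemannian holonomy algebra. The rest of $\f h$ forces symmetries of the holonomy bundle. They form a finite-dimensional Lie algebra $\f d$ with an invariant indefinite scalar product. This is a geometric version of the chiral currents of sigma models, compare \cite{howe-papadopoulos}. Compactness enters through the minimizer of Perelman's functional, as in \cite{gjs}, and we use it twice. It gives an invariant measure, which rules out the non-compact parts of $\f d$. It also gives an integral formula, by which each Ricci-flat factor of $\f b$ either splits off or can be completed to a compact pair.

We do not determine the smallest trivial summand for which a given representation occurs. Already for $(\f{su}(m),\C^m)$ this is an existence problem for non-K\"ahler Calabi-Yau metrics. In particular, we ask {\itshape which flag manifolds occur in Theorem \ref{thm:pluriclosed} with $r=0$}.

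\section{Connections with closed torsion}

\subsection{Curvatures}
In Sections 1 to 4, $(M,g)$ is compact and connected, and $\nabla=\nabla^{LC}+\frac12T$, where $H:=\la T(\cdot,\cdot),\cdot\ra$ is a closed $3$-form. We identify vectors with covectors, and a skew-symmetric endomorphism $a$ with the $2$-form such that $\la a,x\wedge y\ra=\la ax,y\ra$. The symbol $(e_j)$ denotes an orthonormal basis.

Set $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and $\Ric(x,y)=\sum_j\la R(e_j,x)y,e_j\ra$. Since $dH=0$, the first Bianchi identity takes the form \cite[Section 2]{ivanov-stanchev}
\begin{equation}\label{eq:bianchi}\tag{Bnc}
(\nabla_xH)(y,z,w)=\la R(x,y)z,w\ra+\la R(x,z)w,y\ra+\la R(x,w)y,z\ra .
\end{equation}
As the torsion is skew-symmetric, $\nabla$ and $\nabla^{LC}$ give the same divergence on vector fields. The next lemma is known from the generalized Ricci flow \cite{osw, gs}.

\begin{lem}\label{lem:perelman}
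There is $f\in\mathcal C^\infty(M;\R)$ such that, for every $1$-form $\beta$,
$$\int_M\la\Ric+\nabla df,\nabla\beta\ra\,e^{-f}=0 .$$
\end{lem}

\begin{proof}
Put $H^2_{ij}=H_{ikl}H_{jkl}$. Let $e^{-f/2}$ be a positive first eigenfunction of $-4\Delta+\mathrm{Scal}^{LC}-\frac1{12}\tr H^2$, so that
$$S:=\mathrm{Scal}^{LC}-\tfrac1{12}\tr H^2+2\Delta f-|df|^2$$
is constant. Let $\dv_f=e^f\dv e^{-f}$ be the weighted Levi-Civita divergence in the first argument, and $\sigma=\frac12\dv_fH$. Then
$$\Ric+\nabla df=\Ric^{LC}+\mathrm{Hess}f-\tfrac14H^2+\sigma .$$
We have $\dv_f\sigma=0$ and $\dv_f(\Ric^{LC}+\mathrm{Hess}f)=\frac12d(\mathrm{Scal}^{LC}+2\Delta f-|df|^2)$. From $dH=0$ we get $(\dv_fH^2)_j=2\sigma_{kl}H_{jkl}+\frac16\partial_j\tr H^2$. Computing the divergence with $\nabla$ in place of $\nabla^{LC}$ adds $\frac12\sigma_{kl}H_{jkl}$. Hence the weighted $\nabla$-divergence of $\Ric+\nabla df$ is $\frac12dS=0$, and we integrate by parts.
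\end{proof}

\subsection{The Riemannian part of the holonomy}
Let $V$ be a tangent space and $\f h\subseteq\f{so}(V)$ the holonomy algebra. Let $K\subseteq\mathrm O(V)$ be the closure of the full holonomy group, and $\f k$ its Lie algebra. The group $K$ normalizes $\f h$. Consider the $K$-equivariant map
$$\alt\colon V^*\otimes\f h\to\wedge^3V,\qquad \alt(A)=\textstyle\sum_je_j\wedge A_{e_j}.$$
Its kernel $\mathcal P$ is the space of weak curvature tensors of \cite{leistner}. It is also the generalized first prolongation of \cite{cortes-david}, as noticed in \cite{cdm}. Let $\f b\subseteq\f h$ be the span of the values of the elements of $\mathcal P$. It is a $K$-invariant ideal.

\begin{thm}[{\cite{leistner}}]
Suppose that a subalgebra $\f b\subseteq\f{so}(V)$ is spanned by the values of those $Q\in V^*\otimes\f b$ with $\alt(Q)=0$. Then $\f b$ is the holonomy algebra of a Riemannian manifold.
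\end{thm}

So the theorems of de Rham and Berger \cite[Chapter 10]{besse} give
$$V=W\oplus U,\qquad U=\textstyle\bigoplus_iU_i,\qquad\f b=\bigoplus_i\f b_i,$$
where $\f b_i$ acts irreducibly on $U_i$ and trivially on the other summands. Each $(\f b_i,U_i)$ is either the isotropy representation of an irreducible compact symmetric space, or the standard representation of one of
$$\f{su}(m)\ (m\geq3),\qquad\f{sp}(m)\ (m\geq1),\qquad\f g_2,\qquad\f{spin}(7).$$
The connected group $B$ with Lie algebra $\f b$ is compact. After passing to a finite cover, we assume that $K$ preserves each $U_i$. We use the same letter for a $K$-invariant subspace of $V$ and for the parallel subbundle that it defines.

Let $\f z_i$ be the space of $B$-invariant elements of $\wedge^2U_i$ orthogonal to $\f b_i$. It is $\f u(1)$ if $\f b_i=\f{su}(m)$, it is $\f{sp}(1)$ if $\f b_i=\f{sp}(m)$, and it is zero otherwise. We split orthogonally $\f k=\f b\oplus\f k'$ and $\f h=\f b\oplus\f h'$. Then
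$$\f h'\subseteq\f k'\subseteq\f{so}(W)\oplus\textstyle\bigoplus_i\f z_i .$$

Now decompose the torsion as
$$H=H_0+\alt(A),\qquad H_0\perp\alt(V^*\otimes\f h),\quad A\in\mathcal P^\perp\subseteq V^*\otimes\f h .$$
Identity \eqref{eq:bianchi} says that $\nabla_xH=\alt(R(x,\cdot))$. Therefore
\begin{equation}\label{eq:Q}
\nabla H_0=0,\qquad Q^x:=\nabla_xA-R(x,\cdot)\in\mathcal P .
\end{equation}

\begin{defi}
The factor $U_i$ is {\em special} if $\f b_i$ is $\f{su}(m)$, $\f{sp}(m)$, or $\f{spin}(7)$, and $H_0$ restricts to zero on $U_i$. We denote by $V_0$ the sum of $W$ and of the special factors.
\end{defi}

Among these algebras only $\f{su}(3)$ preserves a non-zero $3$-form, and its centralizer does not preserve that form. Recall also that $S^6=\mathrm G_2/\mathrm{SU}(3)$ and $S^7=\mathrm{Spin}(7)/\mathrm G_2$. We get the following.

\begin{rmk}\label{rmk:ordinary}
If $U_i$ is not special, then $\f k'$ acts trivially on $U_i$, and there is a compact Lie algebra $\f g_i=\f b_i\oplus U_i$ with isotropy representation $(\f b_i,U_i)$.
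\end{rmk}

A $4$-form $\Theta$ acts on $2$-forms by $\la\Theta a,a'\ra=\la\Theta,a\wedge a'\ra$. On a special factor there is a $B$-invariant $4$-form acting as $-1$ on $\f b_i$. For $\f{spin}(7)$ it is the Cayley form, up to sign. In the other cases we can take $\Theta=\frac12L\wedge L$ for any complex structure $L\in\f z_i$, and then
\begin{equation}\label{eq:theta}
\Theta a=\la a,L\ra L-a(L\cdot,L\cdot).
\end{equation}

\subsection{The holonomy bundle}
Let $P\to M$ be the closure of a holonomy bundle. It is a compact principal $K$-bundle, with connection form $\vartheta$. The points that can be joined to a given one by horizontal curves are dense. Hence {\em a smooth function on $P$ which is constant in the horizontal directions is constant}. We regard tensors on $M$ as equivariant functions on $P$.

For $x\in V$, let $\xi_x$ be the vector field on $P$ whose horizontal part is the standard horizontal field of $x$, and such that $\vartheta(\xi_x)=A_x$. Let $\mu$ be the measure on $P$ given by $e^{-f}\mathrm{vol}_g$ and by the Haar measure of $K$. Define a $1$-form on $M$ by
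$$\varphi(y)=\textstyle\sum_j\la A_{e_j}y,e_j\ra .$$

\begin{lem}\label{lem:measure}
For $y\in V_0$ we have $\Ric(x,y)=-(\nabla_x\varphi)(y)$ and $\varphi(y)=df(y)$. Moreover, $\xi_y$ preserves $\mu$.
\end{lem}

\begin{proof}
We claim that $\sum_j\la Q_{e_j}y,e_j\ra=0$ for $Q\in\mathcal P$. For $y\in W$ this holds because $\f bW=0$. For $y$ in a special factor, the sum equals $-\la y\wedge\alt(Q),\Theta\ra=0$. The first identity now follows from \eqref{eq:Q}.

Let $\beta$ be the $V_0$-component of $df-\varphi$. Then $\Ric+\nabla df$ agrees with $\nabla\beta$ on $V\otimes V_0$, and Lemma \ref{lem:perelman} gives $\nabla\beta=0$. So $\beta(y)$ is a constant function on $P$.

The standard horizontal fields preserve $e^f\mu$, as $T$ is traceless. The derivative of the function $A_y$ along $k\in\f k$ is
\begin{equation}\label{eq:vertical}
k\cdot A_y=A_{ky}-[k,A_y].
\end{equation}
Taking the trace in $k$, we see that the vertical part of $\xi_y$ has divergence $\varphi(y)$. Thus $\dv_\mu\xi_y=-\beta(y)$. This constant has integral zero, so it vanishes.
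\end{proof}

\section{Symmetries of the holonomy bundle}

\subsection{Bracket formulas}
Pull $g$ and $H$ back to $P$. On $TP\oplus T^*P$ consider the scalar product with $\la\xi+\eta,\xi+\eta\ra=\eta(\xi)$, the projection $\rho$ onto $TP$, and the Dorfman bracket
$$[\xi+\eta,\xi'+\eta']=[\xi,\xi']+\mathcal L_\xi\eta'-\iota_{\xi'}d\eta+H(\xi,\xi',\cdot).$$
Because $dH=0$, this is a Courant algebroid, see \cite{gs}. That is, $[s,\cdot]$ is a derivation, over the vector field $\rho(s)$, of the module structure, of the scalar product, and of the bracket; and $[s,t]+[t,s]=2d\la s,t\ra$.

Let $\cC$ be the negative-definite subbundle of the elements $c_X=X-X^\flat$ with $X$ horizontal. A section of $\cC^\perp$ is a triple $s=(v,Y,\alpha)$ of functions with values in $\f k$, $V$, and $\f k^*$. The triple stands for $\xi+Y^\flat+2\alpha\circ\vartheta$, where $\xi$ has horizontal part $Y$ and $\vartheta(\xi)=v$. In this notation,
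\begin{equation}\label{eq:norm}
\la s,s\ra=|Y|^2+2\alpha(v).
\end{equation}
For $X$ horizontal, let $\cD_Xs$ be the $\cC^\perp$-component of $[c_X,s]=-[s,c_X]$.

\begin{lem}
We have
\begin{equation}\label{eq:D}
\cD_X(v,Y,\alpha)=\bigl(Xv-R(X,Y),\ XY+\alpha(R(X,\cdot)),\ X\alpha\bigr).
\end{equation}
In particular, $\cD$ is a metric connection along the horizontal distribution.
\end{lem}

\begin{proof}
By the definition of the bracket, $[c_X,s]=[X,\xi]-[X,\xi]^\flat+\zeta$, where
$$\zeta=(\mathcal L_\xi g)(X,\cdot)+dY^\flat(X,\cdot)-H(Y,X,\cdot)+2\,d(\alpha\circ\vartheta)(X,\cdot).$$
With the pulled-back connection, we have
\begin{align*}
(\mathcal L_\xi g)(X,Z)&=\la\nabla_XY,Z\ra+\la\nabla_ZY,X\ra,\\
dY^\flat(X,Z)&=\la\nabla_XY,Z\ra-\la\nabla_ZY,X\ra+H(X,Z,Y).
\end{align*}
So $\zeta=2(XY)^\flat+2\alpha(R(X,\cdot))+2(X\alpha)\circ\vartheta$. Finally, $\vartheta([X,\xi])=Xv-R(X,Y)$, and $2Z^\flat\equiv(0,Z,0)$ modulo $\cC$.
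\end{proof}

We identify $k\in\f k$ with $(k,0,0)$, so that $[k,\cdot]$ is the infinitesimal action of $K$. Let $\cB\subseteq\cC^\perp$ be the isotropic $\cD$-parallel subbundle spanned by $\f b$. For $x,y\in V$, set
$$s_x=(A_x,x,0),\qquad s_{x\wedge y}=[s_x,s_y],$$
and define $s_a$ for $a\in\wedge^2V$ by linearity. We have $\rho(s_x)=\xi_x$ and $[k,s_x]=s_{kx}$. By \eqref{eq:Q} and \eqref{eq:D},
\begin{equation}\label{eq:Dsx}
\cD_Xs_x=Q^X_x\in\cB .
\end{equation}

\begin{lem}\label{lem:sa}
The section $s_{x\wedge y}$ lies in $\cC^\perp$, and its components are
\begin{equation}\label{eq:sxy}
\begin{aligned}
v&=(\nabla_xA)_y-(\nabla_yA)_x-R(x,y)+A_{A_xy-A_yx}-[A_x,A_y],\\
Y&=-T(x,y)+A_xy-A_yx,\qquad\alpha(k)=\la kx,y\ra .
\end{aligned}
\end{equation}
Moreover:
\begin{enumerate}
\item $\la s_{x\wedge y},s_z\ra=-H_0(x,y,z)$;
\item if $a\perp\f b$, then $s_a\perp\cB$ and $\cD s_a\in\cB$;
\item the symmetric form $\Psi(a,a'):=\la s_a,s_{a'}\ra$ on $\wedge^2V$ satisfies the first Bianchi identity at each point of $P$.
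\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:Dsx}, $\la s_{x\wedge y},c_X\ra=-\la s_y,[s_x,c_X]\ra=0$. In the same way, $\alpha(k)=-\la s_y,[s_x,k]\ra=\la kx,y\ra$. The components $v$ and $Y$ of $[\xi_x,\xi_y]$ are given by the structure equations of $\nabla$ and by \eqref{eq:vertical}. Then $\la s_{x\wedge y},s_z\ra=\la Y,z\ra+\alpha(A_z)=(\alt(A)-H)(x,y,z)$, which is (1).

For $t\in\Gamma(\cC)$, the bracket $[t,s_y]$ lies in $\cC\oplus\cB$. For $t\in\Gamma(\cB)$, we have $[t,s_y]\equiv s_{ty}$ modulo $\cB$, the right-hand side being defined pointwise. Applying the derivation $[c_X,\cdot]$ to $[s_x,s_y]$, we get
$$\cD_Xs_{x\wedge y}\equiv s_u\mod\cB,\qquad\text{where }u=Q^X_xy-Q^X_yx .$$
Since $\alt(Q^X)=0$, we have $\la u,z\ra=-\la Q^X_z,x\wedge y\ra$. This proves (2).

By (1), the products $\la s_{x\wedge y},s_z\ra$ are constant. So the cyclic sum of $[s_x,s_{y\wedge z}]$ vanishes, and $\la[s_x,s_{y\wedge z}],s_w\ra=-\Psi(y\wedge z,x\wedge w)$. This proves (3).
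\end{proof}

\subsection{The Lie algebra of currents}

\begin{defi}
A {\em current} is a $B$-invariant section $s$ of $\cC^\perp$ such that $s\perp\cB$ and $\cD s\in\cB$. We denote by $\f d$ the space of currents, modulo those which are sections of $\cB$.
\end{defi}

The sections $k$ for $k\in\f k'$, $s_w$ for $w\in W$, and $s_a$ for $a\in\f{so}(W)\oplus\bigoplus_i\f z_i$ are currents.

\begin{prop}\label{prop:d}
The space $\f d$ is a Lie algebra of dimension $2\dim\f k'+\dim W$, with a non-degenerate invariant scalar product. It has the following properties.
\begin{enumerate}
\item The subalgebra $\f k'$ is isotropic, and its orthogonal is $\f k'\oplus s_W$.
\item The map $\rho$ induces an action of $\f d$ on $P/B$ which preserves $\mu$, the horizontal distribution, and the horizontal metric. The kernel of this action is $I_0=\{(0,0,\alpha):\alpha\in\f k^*,\ \alpha|_{\f h}=0\}$.
\item There are homomorphisms $\lambda_i\colon\f d\to\f z_i$ such that $\la\lambda_i(s),a\ra=\la s,s_a\ra$ for $a\in\f z_i$. For $k\in\f k'$, we have $\lambda_i(k)=k|_{U_i}$.
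\item The ideals $\f d_i:=(\ker\lambda_i)^\perp=\{s_a:a\in\f z_i\}$ are mutually orthogonal.
\end{enumerate}
\end{prop}

\begin{proof}
A section $s$ is a current if and only if it is orthogonal to $\cC\oplus\cB$, and $[s,\cdot]$ kills $\f b$ and preserves $\Gamma(\cC\oplus\cB)$. These conditions are stable under brackets. The product of two currents is constant in the horizontal directions, hence constant. So the bracket of currents is skew-symmetric, and it descends to a Lie bracket on $\f d$ for which the product is invariant.

If $s$ is a current and $u\in U$, then $\la s,s_u\ra$ is constant by \eqref{eq:Dsx}. It defines a $B$-invariant linear form on $U$, so it vanishes. An element of $\f d$ is a $\cD$-parallel section of $(\cC\oplus\cB)^\perp/\cB$, and is therefore determined by its value at one point. The values of $k$, $s_w$, and $s_a$, for $k,a\in\f k'$ and $w\in W$, span the orthogonal complement of $s_U$. Thus, at each point,
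\begin{equation}\label{eq:fibre}
(\cC\oplus\cB)^\perp/\cB=\f d\oplus s_U
\end{equation}
orthogonally. This gives the dimension, the non-degeneracy, and (1).

For a current, \eqref{eq:D} shows that $\vartheta([X,\xi])\in\f b$ and that $X\mapsto XY$ is skew-symmetric. So the induced vector field on $P/B$ preserves the horizontal distribution and its metric. It preserves $\mu$ by Lemma \ref{lem:measure}: indeed $\f d$ is spanned by the currents just listed, and $\f k'\subseteq\wedge^2V_0$. The description of the kernel follows from \eqref{eq:D} and the Ambrose-Singer theorem. This proves (2).

Let $s$ be a current and $u\in U$. The section $s_u$ is orthogonal to $\cC\oplus\cB$ and to all currents, hence so is $[s,s_u]$. By \eqref{eq:fibre}, $[s,s_u]\equiv s_{\Lambda(s)u}$ modulo $\cB$ for a function $\Lambda(s)\colon P\to\f{so}(U)$, which satisfies $\la\Lambda(s),a\ra=\la s,s_a\ra$. By Lemma \ref{lem:sa}(2), this product is constant when $a\perp\f b$. So the component of $\Lambda(s)$ orthogonal to $\f b$ is constant. By $B$-equivariance it is an element $\sum_i\lambda_i(s)$ of $\bigoplus_i\f z_i$. The derivation property gives
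$$\Lambda([s,t])=[\Lambda(s),\Lambda(t)]+\rho(s)\Lambda(t)-\rho(t)\Lambda(s).$$
The last two terms lie in $\f b$, and (3) follows.

Let $u\in U_i$ and $u'\in U_j$ with $i\neq j$. By $B$-invariance, $H_0(u,u',\cdot)=0$. By Lemma \ref{lem:sa}, $s_{u\wedge u'}$ then has $\alpha=0$ and $Y=0$. So $\Psi$ restricts to zero on $U_i\wedge U_j$. The Bianchi identity gives $\Psi(\wedge^2U_i,\wedge^2U_j)=0$, which implies (4).
\end{proof}

\section{Holonomy of compact manifolds with closed torsion}

\begin{thm}\label{thm:closed}
Let $M$ be a compact Riemannian manifold with a metric connection whose torsion is a closed $3$-form $H$. Then a finite cover of $M$ is a Riemannian product $N\times M'$, with $H$ pulled back from $M'$, such that:
\begin{itemize}
\item $N$ is a product of simply-connected Ricci-flat manifolds with holonomy $\mathrm{SU}(m)$, $\mathrm{Sp}(m)$, or $\mathrm{Spin}(7)$;
\item the holonomy representation of $M'$ is an isotropy representation of compact type.
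\end{itemize}
Conversely, every isotropy representation of compact type occurs on some such $M$, after adding a trivial summand.
\end{thm}

This section proves the direct statement. The converse is proved in Section \ref{sec:examples}.

\subsection{Special factors}
Fix a special factor $E=U_i$. We call {\em level} of $E$ the trace $\ell$ of $\Psi$ on $\wedge^2E$.

\begin{lem}\label{lem:level}
The level is constant on $P$. If $\ell>0$, then $\f d_i$ is positive-definite, $\lambda_i$ maps it isomorphically onto $\f z_i':=\lambda_i(\f d)$, and $\f b_i\oplus\f z_i'$ is either $\f u(m)$ or $\f{sp}(m)\oplus\f{sp}(1)$.
\end{lem}

\begin{proof}
Write $\wedge^2E=\f b_i\oplus\f z_i\oplus\f r$ orthogonally. For $z\in E$, the form $\iota_zH_0$ restricts to zero on $E$. For $z\perp E$, its restriction is $\f b_i$-invariant, so it lies in $\f z_i$. Since also $\f r\perp\f k$, the section $s_a$ has $\alpha=0$ and $Y=0$ for $a\in\f r$. Hence $\Psi$ restricts to zero on $\f r$.

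The operator $\Theta$ preserves the three summands, and $\tr(\Psi\Theta)=0$ by the Bianchi identity. So $\ell=\tr(\Psi(1+\Theta))$, and only $\f z_i$ contributes to this trace. For $\f{spin}(7)$ we get $\ell=0$. By \eqref{eq:theta}, we get $\ell=\Psi(L,L)$ for $\f{su}(m)$, and
\begin{equation}\label{eq:level-sp}
\ell=\Psi(L_1,L_1)+\tfrac1m\bigl(\Psi(L_2,L_2)+\Psi(L_3,L_3)\bigr)
\end{equation}
for $\f{sp}(m)$, where $L_1,L_2,L_3\in\f z_i$ is any quaternionic triple. These expressions are constant.

Assume $\ell>0$. The map $\f z_i\ni a\mapsto s_a\in\f d$ is the adjoint of the homomorphism $\lambda_i$. So it vanishes on the orthogonal of $\f z_i'$, and $\Psi$ is an invariant form on $\f z_i'$. The algebra $\f z_i'$ is non-zero, hence one-dimensional or simple. Thus $\Psi|_{\f z_i'}$ is a multiple of the standard product, and the multiple is positive. This proves the claims on $\f d_i$.

For $\f{sp}(m)$ with $m\geq2$, permuting the triple in \eqref{eq:level-sp} shows that the three numbers $\Psi(L_j,L_j)$ are equal. Hence $\f z_i'=\f{sp}(1)$. For $m=1$, note that $\f{sp}(1)\oplus\f u(1)=\f u(2)$.
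\end{proof}

\begin{lem}\label{lem:trace}
Denote by a subscript $E$ the restriction of a form to $E$. Then
\begin{equation}\label{eq:trace}
\ell=\dv\varphi_E-|\varphi_E|^2+|H_E|^2+\sum_{e_k\perp E}|(\iota_{e_k}H)_E|^2 .
\end{equation}
Consequently $\ell\geq0$. If $\ell=0$, then $H(E,E,\cdot)=0$ and $\Ric(\cdot,E)=0$.
\end{lem}

\begin{proof}
Let $p,q$ label an orthonormal basis of $E$, and write $s_{e_p\wedge e_q}=(v_{pq},Y_{pq},\alpha_{pq})$. By \eqref{eq:norm},
$$\ell=\sum_{p<q}|Y_{pq}|^2+\sum_{p,q}\la v_{pq}e_p,e_q\ra .$$
Put $\tau=\sum_{p,q}\la A_{e_p}e_q,A_{e_q}e_p\ra$. The five terms of $v$ in \eqref{eq:sxy} contribute to the second sum, in order,
$$\dv\varphi_E,\qquad\dv\varphi_E,\qquad\textstyle\sum_q\Ric(e_q,e_q),\qquad-2\tau,\qquad\tau-|\varphi_E|^2 .$$
The third contribution is $-\dv\varphi_E$ by Lemma \ref{lem:measure}.

Next, $\la Y_{pq},z\ra$ equals $-\la A_ze_p,e_q\ra$ for $z\in E$, and $-H(e_p,e_q,z)$ for $z\perp E$. Since $H_E=\alt(A)_E$, we also have $|H_E|^2=\sum_p|(A_{e_p})_E|^2-\tau$. Adding up gives \eqref{eq:trace}.

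By Lemma \ref{lem:measure}, $e^{-f}(\dv\varphi_E-|\varphi_E|^2)=\dv(e^{-f}\varphi_E)$. Integrating \eqref{eq:trace} against $e^{-f}$ shows that $\ell\geq0$, and that $H(E,E,\cdot)=0$ if $\ell=0$. In this case $\dv\varphi_E=|\varphi_E|^2$. An unweighted integration gives $\varphi_E=0$, whence $\Ric(\cdot,E)=0$.
\end{proof}

\begin{prop}\label{prop:split}
If $\ell=0$, then a finite cover of $M$ is a Riemannian product $N\times M'$, with $TN=E$ and $H$ pulled back from $M'$. The factor $N$ is compact, simply-connected, and Ricci-flat, with holonomy algebra $\f b_i$.
\end{prop}

\begin{proof}
Let $u,u'$ be sections of $E$, and $x,y$ sections of $E^\perp$. We know that $T(u,u')=0$ and $T(u,x)\in E^\perp$. So $E$ is integrable (compare \cite{stecker}), and $\nabla$ induces the Levi-Civita connection on its leaves. The leaves are Ricci-flat, hence real-analytic.

We first show that the leaves have no non-zero local parallel vector fields. By \eqref{eq:bianchi}, for any vector $z$,
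$$\la R(z,x)u,u'\ra=(\nabla_zH)(x,u,u')=0 .$$
So the curvature of the bundle $E$ is just the curvature tensor $R^E$ of the leaves. The second Bianchi identity gives $\nabla_xR^E=0$. By the Ricci identity and induction, all the leafwise covariant derivatives of $R^E$ are parallel along $E^\perp$ as well. Their values span the infinitesimal holonomy algebra of the leaves, which is parallel along $E$ by analyticity. It is thus a $\nabla$-parallel subbundle of $\f{so}(E)$ containing the curvature, and so it equals $\f h|_E$. As $\f h|_E\supseteq\f b_i$, it annihilates no non-zero vector.

Now take $x,y$ locally projectable, so that $[u,x],[u,y]\in E$. Then $\nabla_ux=T(u,x)$ and $\nabla_uy=T(u,y)$. Consider the leafwise $1$-form $\beta=H(\cdot,x,y)$. It is closed, because $d\beta(u,u')=dH(u,u',x,y)$. By \eqref{eq:bianchi},
$$(\nabla_u\beta)(u)=\la R(u,u)x,y\ra+H(u,T(u,x),y)+H(u,x,T(u,y))=0 .$$
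So $\beta$ is parallel on the leaves, and therefore zero.

We have shown that $\iota_uH=0$. Hence $E$ is $\nabla^{LC}$-parallel, the universal cover is a product $N\times\widetilde M'$, and the closed form $H$ comes from $\widetilde M'$. The Riemannian holonomy algebra $\f h|_E$ of $N$ is now a subalgebra of $\f h$. It is spanned by values of elements of $\mathcal P$, so it equals $\f b_i$.

The manifold $N$ is irreducible and Ricci-flat, so it contains no line by the Cheeger-Gromoll theorem. Since $\pi_1(M)$ acts on it cocompactly, $N$ is compact. Its isometry group is finite by Bochner's theorem. The kernel of the action of $\pi_1(M)$ on $N$ gives the required cover.
\end{proof}

By Proposition \ref{prop:split} and induction on the dimension, it remains to treat the case in which {\em every special factor has positive level}. We assume this for the rest of the section.

\subsection{Compactness of the currents}
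By Proposition \ref{prop:d} and Lemma \ref{lem:level}, there is an orthogonal decomposition into ideals
$$\f d=\f d_0\oplus\bigoplus_{U_i\text{ special}}\f d_i,\qquad\f d_0=\bigcap_{U_i\text{ special}}\ker\lambda_i .$$
The isotropic ideal $I_0$ lies in $\f d_0$, because the component $v$ in \eqref{eq:sxy} takes values in $\f h$. Choose a maximal isotropic ideal $I$ of $\f d_0$ containing $I_0$. By invariance of the product, $[I,I^\perp]=0$. We claim that
\begin{equation}\label{eq:transversal}
I\cap(\f k')^\perp=0,\qquad\text{equivalently,}\qquad\f d=\f k'+I^\perp .
\end{equation}
Indeed, a null vector of $\f k'\oplus s_W$ is some $k\in\f k'$. If $k\in I$, then $s_{kw}=[k,s_w]$ is null, so $kW=0$. Moreover $k$ vanishes on the special factors because $\lambda_i(k)=0$, and on the other factors by Remark \ref{rmk:ordinary}.

Consider the Lie algebra $\f e=I^\perp/I$. It has a non-degenerate invariant product, and $\f d$ acts on it by derivations.

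\begin{prop}\label{prop:compact}
There is an orthogonal decomposition $\f e=\f l\oplus\f l^-$ into $\f d$-invariant ideals, where $\f l=\f l_0\oplus\bigoplus_{U_i\text{\rm\ special}}\f d_i$ is positive-definite and $\f l^-$ is negative-definite. The algebra $\f h'$ acts on $\f e$ by inner derivations.
\end{prop}

\begin{proof}
For $s=(v,Y,\alpha)\in\f d$, let $v'(s)$ be the $\f k'$-component of $v$. For $p\in P/B$, put
$$\f m_p=\{s\in\f d:v'(s)(p)=0\}.$$
Then $\f d=\f k'\oplus\f m_p$, and the product is positive semi-definite on $\f m_p$ by \eqref{eq:norm}.

{\itshape Step 1: if $\ad_s$ is nilpotent, then it maps $\f m_p$ into the null space of $\f m_p$.}
Let $\vartheta^1,\dots,\vartheta^d$ be the components of $\vartheta$ along a basis of $\f k'$. By Proposition \ref{prop:d}(2), the form $\nu=e^{-f}\vartheta^1\wedge\dots\wedge\vartheta^d$ on $P/B$ is $\f d$-invariant. Evaluating it at $p$ on the fields $\rho(\f d)$ gives $\nu_p\in\wedge^d\f d^*$, whose kernel is $\f m_p$. If $\phi_t$ is the flow of $\rho(s)$, then
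$$\nu_{\phi_t(p)}=(e^{t\ad_s})^*\nu_p .$$
The left-hand side is bounded, as $P/B$ is compact. The right-hand side is polynomial in $t$. So both are constant, and $\ad_s$ preserves $\f m_p$. On the quotient of $\f m_p$ by its null space, $\ad_s$ is skew-symmetric and nilpotent, hence zero.

{\itshape Step 2: minimal ideals.}
By maximality of $I$, every $\f d$-invariant subspace of $(I^\perp\cap\f d_0)/I$ is non-degenerate. So this algebra is an orthogonal sum of minimal ideals $\f a$ of $\f d/I$, each abelian or simple. If $\f a$ is compact simple, then it is definite and its derivations are inner. If $\f a$ is abelian, then $I^\perp$ acts trivially on it. By \eqref{eq:transversal}, it is then irreducible under the identity component of the compact group $K$, so it is definite too.

Let $\f a$ be abelian or non-compact simple, and let $\chi\colon\f d\to\f{gl}(\f a)$ be the action. The algebra $\f a$ is spanned by ad-nilpotent elements. Their lifts to $I^\perp$ are ad-nilpotent on $\f d$, because $[I^\perp,I]=0$. By Step 1, $\chi(\f m_p)\f a$ is an isotropic ideal of $\f a$. In both cases such an ideal is zero. Thus
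$$\f m_p\subseteq\ker\chi\qquad\text{for every }p .$$
In particular $\chi(\f d)=\chi(\f k')$ is a compact Lie algebra. This excludes the non-compact simple case.

{\itshape Step 3: $\f h'$ acts trivially on an abelian $\f a$.}
Let $s=(v,Y,\alpha)\in(\ker\chi)^\perp$. Since $I^\perp\subseteq\ker\chi$, we have $s\in I\subseteq\ker\chi$. Since $s-v'(s)(p)\in\f m_p$, also $v'(s)(p)\in\ker\chi$. Therefore, at every point,
$$\alpha(v)=\la s,v'(s)(p)\ra=0 .$$
As $s$ is null, \eqref{eq:norm} gives $Y\equiv0$. Now \eqref{eq:D} shows that the constant $\alpha$ annihilates the curvature everywhere, so $s\perp\f h'$. This proves that $\f h'\subseteq\ker\chi$.
\end{proof}

\subsection{The homogeneous model}\label{subsec:model}
Let $\f k_0=\f k'\cap I^\perp$. It is an ideal of $\f k'$, and it lies in $\f h'$ because $I\supseteq I_0$. Write $\f h'=\f k_0\oplus\f k_1$ as a sum of ideals.

By \eqref{eq:transversal}, the space $(\f k')^\perp\cap I^\perp$ maps onto $(\f k')^\perp/\f k'\cong W$ with kernel $\f k_0$. It also embeds in $\f e$, and by counting dimensions its image is the orthogonal of $\f k_0$. Thus $\f k_0$ is an isotropic subalgebra of $\f e$, and $\f k_0^\perp/\f k_0\cong W$ is positive-definite. It follows that $\f k_0$ projects isomorphically onto $\f l^-$ and injectively into $\f l$. Call $j\colon\f k_0\to\f l$ the latter projection, and let $\f w$ be the orthogonal of $j(\f k_0)$ in $\f l$. Then $\f k_0^\perp=\f k_0\oplus\f w$, so that
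$$\f l=j(\f k_0)\oplus\f w,\qquad\f w\cong W\ \text{ as $\f h'$-modules}.$$

We extend $j$ to $\f k_1$. For $k\in\f k_1$, the $\f d_i$-component of $j(k)$ is that of $k$. Its $\f l_0$-component is the unique element of $[\f l_0,\f l_0]$ which induces on $\f l_0$ the same derivation as $k$; it exists by Proposition \ref{prop:compact}. In this way $j\colon\f h'\to\f l$ is a homomorphism, $\ad_{j(h)}$ is the action of $h$ on $\f l$, and $\lambda_i(j(h))=h|_{U_i}$ for each special factor.

For a special factor, identify $\f d_i$ with $\f z_i'$ through $\lambda_i$. By Lemma \ref{lem:level}, $(\f b_i\oplus\f d_i,U_i)$ is the isotropy representation of a complex or quaternionic projective space. Let $\f g_i=\f b_i\oplus\f d_i\oplus U_i$ be the corresponding compact Lie algebra. For the other factors, take $\f g_i$ as in Remark \ref{rmk:ordinary}. The compact Lie algebra
$$\f g=\f k_1\oplus\f l_0\oplus\textstyle\bigoplus_i\f g_i$$
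contains $\f k_1\oplus\f l\oplus\f b$ as a subalgebra. We embed $\f h=\f k_0\oplus\f k_1\oplus\f b$ in it by
$$k_0+k_1+b\longmapsto\bigl(k_1,\ j(k_0+k_1),\ b\bigr).$$
Then
\begin{equation}\label{eq:model}
\f g=\f h\oplus\f w\oplus U,
\end{equation}
and the action of $\f h$ on $\f w\oplus U\cong V$ is the holonomy representation. This proves the direct statement of Theorem \ref{thm:closed}.\qed

\section{Holonomy of compact pluriclosed manifolds}

On a Hermitian manifold, $\nabla^+$ is the only Hermitian connection whose torsion is a $3$-form. This form has type $(2,1)+(1,2)$, and it is closed exactly when the metric is pluriclosed \cite{bismut}.

\begin{thm}\label{thm:pluriclosed}
Every compact pluriclosed manifold has a finite cover which is a Hermitian product $N\times X'$ with the following properties. The factor $N$ is simply-connected, K\"ahler, and Ricci-flat. The holonomy representation of $\nabla^+$ on $T^{1,0}X'$ is $(\f h,\f n\oplus\C^r)$, where $(\f h,\f n)$ is of flag type, $\C^r$ is trivial, and $2r\geq\dim\f c-\dim\f h$.

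Conversely, every representation of flag type becomes, after adding a trivial summand, the holonomy representation of $\nabla^+$ on a compact pluriclosed manifold.
\end{thm}

\begin{proof}[Proof of the direct statement]
The complex structure is parallel and preserves each $U_i=\f b_iV$. So the splittings of Proposition \ref{prop:split} are Hermitian, and the factors that split off are K\"ahler. We may therefore assume that \eqref{eq:model} holds. We claim that
$$\f q=\f h_\C\oplus\f w^{1,0}\oplus U^{1,0}$$
is a subalgebra of $\f g_\C$. All products are extended $\C$-bilinearly.

Since $\f k\subseteq\f u(V)$, the form $H_0=H-\alt(A)$ has no $(3,0)$-part, and $\la kx,y\ra=0$ for $k\in\f k$ and $x,y\in V^{1,0}$. By Lemma \ref{lem:sa},
\begin{equation}\label{eq:type}
\la k+s_z,\ s_{x\wedge y}\ra=0\qquad\text{for }k\in\f k_\C\text{ and }x,y,z\in V^{1,0}.
\end{equation}
The elements of $\f w^{1,0}$ are represented by currents $k+s_w$ with $w\in W^{1,0}$. Hence $\la[\cdot,\cdot],\cdot\ra$ vanishes on $\f w^{1,0}$. In other words, $[\f w^{1,0},\f w^{1,0}]$ lies in the orthogonal of $\f w^{1,0}$ in $\f l_\C$, which is
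$$\f q_0:=j(\f k_0)_\C\oplus\f w^{1,0}\subseteq\f q .$$

A non-special factor is Hermitian symmetric. Indeed, $\f g_2$ preserves no complex structure, and the $\f{su}(3)$-invariant $3$-forms have type $(3,0)+(0,3)$. Such a factor commutes with $\f w$ and satisfies $[U_i,U_i]\subseteq\f b_i$.

Let $U_i$ be special and $u,u'\in U_i^{1,0}$. The $\f z_i$-component of $u\wedge u'$ lies in $\wedge^2U_i^{1,0}$, so \eqref{eq:type} gives
$$\la\lambda_i(s)u,u'\ra=0\qquad\text{for }s\in\f q_0 .$$
This shows first that $[\f w^{1,0},U_i^{1,0}]\subseteq U_i^{1,0}$. Next, let $z$ be the $\f d_i$-component of $[u,u']\in(\f b_i\oplus\f d_i)_\C$. By invariance of the Killing form of $\f g_i$, the product $\la z,s\ra$ is a fixed multiple of $\la\lambda_i(s)u,u'\ra$. So $z\in\f q_0^\perp=\f w^{1,0}$. The claim follows.

We have $\f q+\bar{\f q}=\f g_\C$ and $\f q\cap\bar{\f q}=\f h_\C$. We conclude by the argument of Wang and Tits \cite{wang, tits}. Since $\f g+\f q=\f g_\C$, the orbit of $\f q$ in the Grassmannian under the compact adjoint group is open in its orbit under the complex adjoint group. So the two orbits coincide, and the normalizer $\f p=\f c_\C\oplus\f n$ of $\f q$ is parabolic. The ideal $\f q$ of $\f p$ is stable under a maximal torus of $\f c$. For each root $\gamma$, it contains at least one of the root spaces of $\pm\gamma$. Hence it contains $\f n$ and every simple ideal of $\f c_\C$. Therefore
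$$[\f c,\f c]\subseteq\f h\subseteq\f c,\qquad V^{1,0}\cong\f q/\f h_\C\cong\f n\oplus\C^r,\qquad2r=\dim\f c-\dim\f h .$$
As $\f h$ acts faithfully on $\f n$, it embeds in the semisimple part of $\f g$, and $\f c$ contains no simple ideal of $\f g$. Dividing by the centre of $\f g$ gives the statement.
\end{proof}

\begin{rmk}
The representations $(\f{su}(m),\C^m)$ and $(\f{sp}(m),\C^{2m}\oplus\C)$ are of flag type. They come from $\C\mathbb P^m$ and from $\mathrm{Sp}(m+1)/\mathrm{Sp}(m)\mathrm U(1)$. So the holonomy of the whole product $N\times X'$ is of flag type, up to trivial summands.
\end{rmk}

\begin{cor}\label{cor:consequences}
Let $X$ be a compact complex manifold with a pluriclosed metric.
\begin{enumerate}
\item Assume that the holonomy algebra of $\nabla^+$ annihilates no non-zero vector; this holds when $\chi(X)\neq0$. Then the holonomy representation of $X'$ is the isotropy representation $(\f c,\f n)$ of a flag manifold.
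\item If, in addition, $X$ is a threefold and the metric is not K\"ahler, then $N$ is a point and the flag manifold is one of
\begin{gather*}
\mathrm{SU}(4)/\mathrm U(3),\quad\mathrm{SO}(5)/\mathrm{SO}(3)\mathrm{SO}(2),\quad\mathrm{Sp}(2)/\mathrm{Sp}(1)\mathrm U(1),\\
\mathrm{SU}(3)/\mathrm U(1)^2,\quad\C\mathbb P^2\times\C\mathbb P^1,\quad(\C\mathbb P^1)^3 .
\end{gather*}
\end{enumerate}
\end{cor}

\begin{proof}
A trivial summand makes the top Chern form of $\nabla^+$ vanish. If there is none, then $r=0$, and so $\f h=\f c$. In (2), if $N$ were not a point, then $X'$ would have complex dimension at most one and the metric would be K\"ahler. The list is that of the flag manifolds of complex dimension three.
\end{proof}

\section{Realization of the holonomy representations}\label{sec:examples}

\subsection{Double cosets}
The construction below is that of the target spaces of gauged Wess-Zumino-Witten models \cite{gmm, kazama-suzuki, klimcik-severa}; see \cite{orly} for their description as pseudo-Riemannian quotients. Related homogeneous examples appear in \cite{podesta-raffero, lauret-will}. We give a proof because we need the exact holonomy.

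Let $D$ be a Lie group with a bi-invariant metric of signature $(n+k,k)$, and put $\Omega=\la[\cdot,\cdot],\cdot\ra$. Let $S_1,S_2$ be connected $k$-dimensional subgroups with isotropic Lie algebras $\f s_1,\f s_2$. The spaces $V_a=\f s_a^\perp/\f s_a$ are then positive-definite.

\begin{lem}\label{lem:cosets}
Suppose that $S_2\times S_1$ acts freely and properly on $D$, by left and right translations, and that $\f s_a$ acts faithfully on $V_a$ for $a=1,2$. Then $M=S_2\backslash D/S_1$ has a metric connection with closed skew-symmetric torsion and with holonomy representation $(\f s_1,V_1)$.

Suppose also that $V_1$ has an $\f s_1$-invariant orthogonal complex structure, and that $\Omega$ vanishes on a lift of $V_1^{1,0}$ to $(\f s_1^\perp)_\C$. Then this is the Strominger-Bismut connection of a pluriclosed structure.
\end{lem}

\begin{proof}
Trivialize $TD$ by left translations. The vertical space at $x$ is $\f s_1\oplus\f s_x$, where $\f s_x=\mathrm{Ad}_{x^{-1}}\f s_2$. The null vectors of $\f s_1^\perp$ lie in $\f s_1$, so the pairing between $\f s_1$ and $\f s_x$ is non-degenerate. Hence $\f s_1^\perp\cap\f s_x^\perp$ is the horizontal space of a principal connection. It is isometric to $V_1$ and to $\f s_x^\perp/\f s_x$. Thus $TM=D\times_{S_2\times S_1}V_1$, with $S_2$ acting trivially on $V_1$, and $TM$ inherits a metric connection.

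Let $X,Y,Z$ be horizontal lifts, regarded as $\f s_1^\perp$-valued functions. Then $\nabla_XY$ is $X(Y)$ modulo $\f s_1$. The bracket of the vector fields is $X(Y)-Y(X)+[X,Y]$, where the last bracket is the pointwise one. So the torsion is the $3$-form $H(X,Y,Z)=-\Omega(X,Y,Z)$.

Write the vertical part of the bracket of the vector fields as $F_1(X,Y)+F_2(X,Y)\in\f s_1\oplus\f s_x$. Pairing with $\f s_1$, and arguing in the same way with right translations, we get
$$\la s,F_2\ra=\iota_s\Omega\quad(s\in\f s_1),\qquad\la s,F_1\ra=-\iota_s\Omega\quad(s\in\f s_x)$$
on horizontal vectors. Since $d\Omega=0$, only the vertical parts of the brackets contribute to $dH$. So $dH$ is a multiple of $\la F_1\wedge F_2\ra-\la F_2\wedge F_1\ra=0$.

The curvature of $TM$ is $-F_1$. If $s\in\f s_x$ is orthogonal to all the values of $F_1$ at $x$, then $s$ acts trivially on $\f s_x^\perp/\f s_x$, so $s=0$. Hence these values span $\f s_1$, and the holonomy algebra is $\f s_1$.

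Under the last assumption, $M$ has a parallel almost complex structure. The condition on $\Omega$ does not depend on the lift, so $H$ has no $(3,0)$-part. This means that the Nijenhuis tensor vanishes.
\end{proof}

\subsection{Compact examples}

\begin{proof}[Proof of the converse in Theorems \ref{thm:closed} and \ref{thm:pluriclosed}]
Let $G$ be a compact connected group with a bi-invariant metric, and let $\f h\subseteq\f g$ act faithfully on $\f g/\f h$. Write $\f h=[\f h,\f h]\oplus\f t$, with $\f t$ the centre. Let $S'\subseteq G$ be the compact connected subgroup with Lie algebra $[\f h,\f h]$. Regard $\f t$ as a vector group, put $S=S'\times\f t$, and define $\iota\colon S\to G$ by $\iota(s',t)=s'\exp t$.

Let $Z$ be a point or a circle, and $L=G\times G\times\f t\times Z$. For $s=(s',t)\in S$, set
$$\iota_1(s)=(\iota(s),1,t,1),\qquad\iota_2(s)=(1,\iota(s),-t,1).$$
These two embeddings induce the same metric on $S$. Give $D=L\times S$ the difference of the metrics of $L$ and of $S$, and let $S_a$ be the graph of $\iota_a$. Both $S_a$ are isotropic. Moreover $V_a\cong\f l/\iota_a(\f h)$, where now $\f l$ is the Lie algebra of $L$. This is the sum of $\f g/\f h$ and of a trivial representation.

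We have $S_2\backslash D\cong L$, and $S_1\cong S$ acts on it by
$$(x,y,u,z)\longmapsto\bigl(x\,\iota(s),\ \iota(s)^{-1}y,\ u+2t,\ z\bigr).$$
This action is free and proper. Its quotient is the compact manifold $(G\times_{S'}G)\times Z$. Lemma \ref{lem:cosets} gives the converse in Theorem \ref{thm:closed}.

Now let $(\f h,\f n)$ be of flag type. Take the parabolic subalgebra of $\f l_\C$ formed by $\f c_\C\oplus\f n$ in the first copy of $\f g_\C$, a Borel subalgebra in the second copy, and the centre. Write it as $(\f c_L)_\C\oplus\f n_L$. Then $[\f c_L,\f c_L]\subseteq\iota_1(\f h)\subseteq\f c_L$, so the orthogonal $\f a$ of $\iota_1(\f h)$ in $\f c_L$ is central in $\f c_L$. Choose $Z$ so that $\f a$ has even dimension, and choose an orthogonal complex structure on $\f a$. Set $V_1^{1,0}=\f n_L\oplus\f a^{1,0}$. Its brackets lie in $\f n_L$, so $\Omega$ vanishes on it. As an $\f h$-module, it is the sum of $\f n$ and of a trivial representation. Lemma \ref{lem:cosets} gives the converse in Theorem \ref{thm:pluriclosed}.
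\end{proof}

\begin{rmk}\label{rmk:local}
Lemma \ref{lem:cosets} holds locally, near any point where the action is locally free. Given any $\f h\subseteq\f{so}(V)$, consider the Lie algebra $\f h\ltimes(V\oplus\f h^*)$. Here $\f h^*$ is central in $V\oplus\f h^*$, and $[x,y](h)=\la hx,y\ra$ for $x,y\in V$. The product is given by the metric of $V$ and by duality. Take $\f s_1=\f s_2=\f h$. A generic element of $V\oplus\f h^*$ has zero stabilizer in $\f h$, so the action is locally free at its exponential. The local quotient, a non-abelian T-dual of flat space, has holonomy representation $(\f h,V)$. It is pluriclosed when $\f h\subseteq\f u(V)$. So both theorems are global in nature.
\end{rmk}

\end{document}
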